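\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\cD{\mathcal D}
\newcommand\cH{\mathcal H}
\newcommand\cN{\mathcal N}
\newcommand\cW{\mathcal W}
\newcommand\eps{\varepsilon}
\newcommand\hX{\widehat X}
\newcommand\hN{\widehat N}
\newcommand\dist{\operatorname{dist}}
\newcommand\av{\operatorname{av}}

\begin{document}
\title{Hodge theory on Cheeger spaces with non-conic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Albin, Leichtnam, Mazzeo and Piazza showed that a mezzoperversity on a stratified pseudomanifold with an iterated conic metric determines a self-adjoint de Rham operator with compact resolvent. We prove this, together with the Hodge theorem and Poincar\'e duality, for a class of metrics that need not be conic. Our spaces have arbitrary depth, and their normal slices are built from arbitrary isolated subanalytic singularities and from horns of arbitrary exponent. In particular, a compact real algebraic or subanalytic set with isolated singularities, with its induced metric, has finite dimensional $L^2$ cohomology and discrete Hodge spectrum in every degree.
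\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper concerns the Hodge theory of singular spaces whose metrics are not conic.

The regular part of a compact algebraic or subanalytic set can be given a metric which is an iterated cone near the singular strata. It also inherits a metric from the ambient space, and in general the two are not quasi-isometric. Even at an isolated singular point, the links of radius $r$, rescaled to unit size, can pinch and collapse as $r\to0$, at different rates in different places. For example, the rescaled links of
\[
\{(x,y,z)\in\R^3\times\R\times\R:\ z>0,\ z^2|x|^2=(z^2-y^2)(y^2+z^4)\}\cup\{0\}
\]
are dumbbells, and the first positive eigenvalue of their Laplacians is $O(r)$.

On an incomplete manifold the exterior derivative has a maximal domain
\[
\cD_{\max}(d)=\{u\in L^2: du\in L^2\}
\]
and a minimal domain $\cD_{\min}(d)$, the graph closure of the compactly supported forms. Cheeger \cite{Ch79,Ch80} developed the Hodge theory of these complexes for cones and horns. For isolated cones he also introduced ideal boundary conditions lying between the two. Albin, Leichtnam, Mazzeo and Piazza \cite{ALMP} extended these conditions to smoothly stratified spaces of any depth. Their datum, a \emph{mezzoperversity}, is a flat subbundle of the middle cohomology of the links along each stratum. For a rigid, suitably scaled, iterated incomplete edge (iie) metric, they prove that the resulting de Rham operator is self-adjoint with compact resolvent. Their proof uses the dilation invariance of the cones and a lower bound for the positive spectrum of the links. Both fail in the example above.

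We work with the following larger class, defined precisely in \S\ref{sec:bc}. Let $S\subset\R^m$ be any subanalytic germ with an isolated singularity at the origin. Let $g_S$ be its induced metric and $r=|x|$. A stratified space is \emph{admissible} if near each singular point it is quasi-isometric to
\[
\R^h\times\big((S\times Z)/(\{0\}\times Z)\big),\qquad |dy|^2+g_S+r^{2c}g_Z,
\]
for some such $S$, some $c>0$ and some compact admissible $Z$ of lower dimension. The iie metrics are the case in which $S$ is a half-line and $c=1$ at every stage. Other values of $c$ give iterated horns. Taking $Z$ to be a point gives isolated subanalytic singularities and edges modelled on them. For an admissible space a mezzoperversity consists, at each stratum, of a degree and a flat subbundle of a finite rank bundle, the local cohomology of $\cD_{\max}/\cD_{\min}$ in that degree.

\begin{maintheorem}\label{thm:main}
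Let $(\hX,g)$ be a compact admissible space. Every mezzoperversity $\cW$ determines a Hilbert complex $(d,\cD_\cW(d))$ whose de Rham operator $d+\delta$ is self-adjoint and has compact resolvent. The space $\cH^*_\cW(\hX)$ of harmonic forms is finite dimensional, and
\[
L^2=\cH^*_\cW(\hX)\oplus\operatorname{Im}d\oplus\operatorname{Im}\delta,\qquad \cH^*_\cW(\hX)\cong H^*_\cW(\hX):=H^*(d,\cD_\cW(d)).
\]
The domain $\cD_\cW(d)$ and its cohomology depend on $g$ only through its quasi-isometry class. For iie metrics, the domains obtained in this way are those of \cite{ALMP}.
\end{maintheorem}

This contains \cite[Theorem 1]{ALMP}, and the proof does not use that theorem. The two extreme mezzoperversities give the following.

\begin{maincor}\label{cor:main}
Let $\hX\subset\R^m$ be a compact subanalytic set which is a $C^1$ manifold of pure dimension off a finite set, with the induced metric. Its $L^2$ cohomology is finite dimensional and is represented by harmonic forms. The Laplacians of the maximal and minimal complexes have discrete spectrum in every degree.
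\end{maincor}

There are two main difficulties, both caused by the degeneration of the links of $S$. The first is to control their small eigenvalues. For every $\eps>0$ we construct a parametrix for $d$ on the rescaled link of radius $r$. It has norm at most $r^{-\eps}$, and its error has rank bounded independently of $r$. The range of the error is spanned by forms built from subanalytic functions and their logarithms. O-minimality then produces a gap in the spectrum that persists as $r\to0$.

The second difficulty is that there is no indicial operator. The gap reduces the radial problem to a linear recursion of finite rank, whose coefficients are not constant. We use o-minimality again to show that this recursion is Lyapunov regular. Its Lyapunov exponents take the place of the indicial roots, and yield a weighted Poincar\'e lemma on $S$ (Theorem \ref{thm:poincare}).

The closest earlier results beyond \cite{ALMP} seem to be these. Teleman \cite{Te} developed Hodge theory on Lipschitz manifolds, and Lott \cite{Lo} proved compactness of the resolvent on spaces that are locally bi-Lipschitz to iterated cones. \'Alvarez L\'opez, Calaza and Franco \cite{ACF} proved discreteness, with an eigenvalue estimate, for the minimal and maximal complexes of iterated horns with exponents $c\le1$ and their products. Grieser \cite{Gr} treated real analytic surfaces with isolated singularities. For a complex projective variety of complex dimension $n$ with isolated singularities, K\"ahler methods give the $L^2$ cohomology \cite{Oh}, and discreteness outside the degrees $n$ and $n\pm1$ \cite{GL}. Corollary \ref{cor:main} covers those degrees for the de Rham complex. For general bounded subanalytic manifolds, Valette \cite{V24} proved finiteness of $L^p$ cohomology and an $L^p$ Hodge theorem when $p$ is large or close to $1$, with thresholds depending on the set; see also \cite{Sh}. To our knowledge, Corollary \ref{cor:main} is new in dimensions at least three, even as regards finiteness of the cohomology.

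Duality extends as well. Each $\cW$ has a dual mezzoperversity $D\cW$. Following \cite{ALMP}, we call an oriented space with a self-dual mezzoperversity a \emph{Cheeger space}.

\begin{maintheorem}\label{thm:dual}
If $\hX$ is compact, admissible and oriented of dimension $n$, then integration is a nondegenerate pairing $H^k_\cW(\hX)\times H^{n-k}_{D\cW}(\hX)\to\R$. If $\cW$ is self-dual and $4$ divides $n$, the signature operator is Fredholm and its index is the signature of this pairing.
\end{maintheorem}

We do not treat the induced metric on an arbitrary subanalytic set: non-isolated singularities are covered only when they have the local form above. Nor do we identify $H^*_\cW$ with a topological invariant. Already for horns it depends on the exponents.

\section{Boundary conditions at the singular strata}\label{sec:bc}

In this section we define the spaces and the boundary conditions. We then record two formal lemmas, on compactness and on products.

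\subsection{Admissible spaces}
A \textbf{stratified space} $\hX$ of dimension $n$ is a locally compact, separable, metrizable space with a finite filtration by closed sets. The successive differences, called strata, are topological manifolds. The top stratum $X$ is open and dense. It is a Lipschitz $n$-manifold with a measurable Riemannian metric $g$, which in charts is locally comparable to the Euclidean metric.

An \textbf{isomorphism} is a homeomorphism that preserves strata, is locally bi-Lipschitz on $X$, and makes the metrics comparable near every point of $\hX$. A function is \textbf{Lipschitz} if it is continuous on $\hX$, locally Lipschitz on $X$, and has bounded differential near every point of $\hX$.

Let $S\subset\R^m$ be a closed subanalytic germ at $0$ such that $S^\circ=S\setminus\{0\}$ is a nonempty $C^1$ submanifold of pure positive dimension. We represent $S$ by its part in a small ball $\{r<r_0\}$. For a compact stratified space $Z$ and $c>0$, put
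\[
N=N(S,Z,c)=(S\times Z)/(\{0\}\times Z),\qquad g_N=g_S+r^{2c}g_Z .
\]
The strata of $N$ are the vertex $o$ and those of $N^\circ=S^\circ\times Z$.

\begin{definition}
A stratified space is \textbf{admissible} if each point of a singular stratum of dimension $h$ has a neighborhood isomorphic to $B\times N(S,Z,c)$, with the stratum corresponding to $B\times\{o\}$. Here $B\subset\R^h$ is an open cube and $Z$ is compact and admissible.
\end{definition}

The definition is inductive, since $\dim Z<n$. Admissible spaces have Lipschitz partitions of unity. For small $r_0$, Corollary \ref{cor:cyl} identifies $S^\circ$ with a cylinder. We can therefore double $N$ along $\{r=r_0\}$ and obtain a compact admissible space $\hN$ with two vertices.

\subsection{Mezzoperversities}
Forms are real, and may be either ordinary or twisted by the orientation bundle of $X$. Everything below applies to both kinds. In a pairing $\int u\wedge v$ there is one form of each kind.

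\begin{definition}
Consider the sheaf on $\hX$ of forms $u$ on $X$ such that $u$ and $du$ are square integrable near every point of $\hX$. A \textbf{boundary condition} is a graded subsheaf $\cD$ which equals the whole sheaf over $X$, is stable under $d$ and under multiplication by Lipschitz functions, and is closed under local convergence in the graph norm of $d$.
\end{definition}

Intersections of boundary conditions are boundary conditions. Hence any collection of local sections generates one, and this construction commutes with restriction to open sets.

The \textbf{dual} condition $\cD^\perp$ consists of the forms $v$ such that
\[
[u,v]:=\int_X d(u\wedge v)=0
\]
for all compactly supported sections $u$ of $\cD$. The $L^2$ sections of $*\cD^\perp$ with $L^2$ codifferential form the adjoint domain of these compactly supported sections. It follows that $\cD^{\perp\perp}=\cD$. If $\hX$ is compact, the global sections of $\cD$ form a Hilbert complex. Its de Rham operator $d+\delta$ is self-adjoint on $\cD(\hX)\cap *\cD^\perp(\hX)$; see \cite{BL}.

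Let $Y$ be a closed stratum, and suppose $\cD$ is given on $\hX\setminus Y$. Let $\cD_{\max}$ consist of the forms, locally $L^2$ on $\hX$ together with their differentials, that lie in $\cD$ off $Y$. Let $\cD_{\min}$ consist of the local graph limits of such forms vanishing near $Y$. The cohomology sheaves
\[
\mathbf H^p=\mathbf H^p(\cD_{\max}/\cD_{\min})
\]
are supported on $Y$. Given an integer $p$ and a subsheaf $W\subset\mathbf H^p$, let $\cD_W$ be the boundary condition generated by
\begin{enumerate}
\item the sections of $\cD_{\min}$;
\item the sections of $\cD_{\max}$ of degree less than $p$;
\item the sections $u$ of $\cD_{\max}$ of degree $p$ with $du\in\cD_{\min}$ whose class lies in $W$.
\end{enumerate}
The integer $p$ may vary between components of $Y$. This is an analytic version of Deligne's truncation, in the refined form used in \cite{ABLMP}.

\begin{definition}\label{def:mezzo}
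A \textbf{mezzoperversity} $\cW$ on an admissible space is a choice, at each singular stratum in order of increasing codimension, of a degree $p$ and a flat subbundle $W\subset\mathbf H^p$. The sheaf $\mathbf H^p$ is formed using the conditions already imposed. The resulting boundary condition is denoted $\cD_\cW$, and its space of global sections is denoted $\cD_\cW(d)$.
\end{definition}

This presupposes that each $\mathbf H^p$ is a local system of finite rank, which is part of Proposition \ref{prop:ind}.

\subsection{Compactness and products}
We say that $\cD$ has \textbf{property (C)} if
\[
\int u_j\wedge v_j\to0
\]
whenever $u_j\in\cD$ and $v_j\in\cD^\perp$ are supported in a fixed compact set and tend weakly to zero in the graph norm. This is the conclusion of the div-curl lemma; compare \cite{RRT}. It is invariant under isomorphisms and symmetric in $\cD$ and $\cD^\perp$. By a partition of unity it is also local.

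When $d+\delta$ has compact resolvent, write $\Pi$ for the harmonic projection and $G=\delta\Delta^{-1}(1-\Pi)$. Then $G$ is compact and $1-\Pi=dG+Gd$ on the domain of $d$.

\begin{lemma}\label{lem:C}
On a compact space, (C) holds if and only if $d+\delta$ has compact resolvent.
\end{lemma}

\begin{proof}
If (C) holds and $u_j$ tends weakly to zero in the domain of $d+\delta$, take $v_j=*u_j$ to get $\|u_j\|\to0$. Conversely, if the resolvent is compact, then
\[
\int u_j\wedge v_j=\int(\Pi u_j+Gdu_j)\wedge v_j\pm\int Gu_j\wedge dv_j\to0.\qedhere
\]
\end{proof}

Let $I$ be a bounded interval and $u=\alpha(a)+da\wedge\beta(a)$ a form on a product $I\times L$. Set
\[
\av u=\frac1{|I|}\int_I\alpha(a)\,da,\qquad K_Iu(a)=\frac1{|I|}\int_I\int_b^a\beta(a')\,da'\,db .
\]
Then $\|K_I\|\le|I|$, the operator $\av$ commutes with $d$, and
\begin{equation}\label{eq:interval}
u=dK_Iu+K_Idu+\av u
\end{equation}
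whenever $u,du\in L^2$. Iteration gives the same formula for a cube $B$, with an operator $K_B$.

Let $M$ be a Lipschitz manifold and $\cD$ a boundary condition on $Z$. We write $M\times\cD$ for the boundary condition on $M\times Z$ generated by pull-backs of sections of $\cD$. For twisted forms one uses local orientations of $M$. The sections whose pull-backs lie in a given boundary condition themselves form a boundary condition. Hence $M'\times(M\times\cD)=(M'\times M)\times\cD$.

\begin{lemma}\label{lem:prod}
Let $\T$ be a flat torus of dimension $h$.
\begin{enumerate}
\item[(i)] A compactly supported form with $u,du\in L^2$ lies in $\T\times\cD$ if and only if its Fourier coefficients lie in the complexification of $\Lambda^*\R^h\otimes\cD$. Consequently $(\T\times\cD)^\perp=\T\times\cD^\perp$.
\item[(ii)] If $Z$ is compact and $B\subset\T$ is a cube, then $K_B$ and $\av$ send global sections of $\T\times\cD$ to sections of $B\times\cD$ and of $\cD$, respectively.
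\item[(iii)] If $Z$ is compact and $\cD$ has (C), then $M\times\cD$ has (C). The operators $G$ and $\Pi$ of $Z$, acting fiberwise with the usual signs, preserve $M\times\cD$ and satisfy $1-\Pi=dG+Gd$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
Fourier series converge in the graph norm, so the condition in (i) is sufficient. The forms satisfying it are stable under $d$ and under graph limits. They are also stable under multiplication by a Lipschitz function. It suffices to check this on trigonometric polynomials, where it holds because the Fourier coefficients of the function are Lipschitz on $Z$. These forms therefore define a boundary condition containing the pull-backs, and this proves necessity.

Part (ii) holds for trigonometric polynomials and follows by continuity. The same argument gives the last assertion of (iii) when $M=\T$. On the Fourier mode $\xi$, the Laplacian of $\T\times Z$ is $|\xi|^2+\Delta_Z$. It therefore has compact resolvent. Both assertions of (iii) are local in $M$.
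\end{proof}

\section{Subanalytic families}

This section provides the geometric input, a bi-Lipschitz trivialization with uniform constants.

\subsection{Definable and constructible objects}
\textbf{Definable} means globally subanalytic. We use the following standard facts freely \cite{DM96,V25}. Choices can be made definably. A definable family of finite sets has bounded cardinality. A uniformly bounded definable family of curves has uniformly bounded variation. A definable $C^1$ function has finitely many critical values. A positive definable function of $t$ is bounded below by a power of $t$ as $t\to0$.

We need four deeper results. Here $y$ is a parameter, and $\asymp$ means comparability with constants independent of $y$.

\smallskip
\noindent\textbf{(P)} \emph{Preparation} \cite{Pa,LR}. For a definable function $F(y,a)$ with $a\in\R$, there is a finite cell decomposition with the following property. On each cell that is open in the direction of $a$, one has $|F|\asymp c(y)|a-\vartheta(y)|^\alpha$. Here $\alpha\in\mathbb Q$, the functions $c$ and $\vartheta$ are definable, and the graph of $\vartheta$ misses the cell.

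\smallskip
\noindent\textbf{(V1)} \emph{Regular vectors} \cite[Theorem 2.2]{V23}, \cite[Theorem 3.1.4]{V25}. Given a definable family of nowhere dense subsets of $\R^m$, there is a definable, uniformly bi-Lipschitz family of homeomorphisms of $\R^m$ carrying them into the graphs of finitely many definable, uniformly Lipschitz functions $\xi_1\le\dots\le\xi_l$ on $\R^{m-1}$.

\smallskip
\noindent\textbf{(V2)} \cite{V05}, \cite[\S3.2]{V25}. For a definable function $F(y,x)\ge0$ with $x\in\R^m$, there is a finite definable partition of its domain such that on each part either $F=0$ or
\[
F\asymp c(y)\prod_j\dist(x,W_{j,y})^{\alpha_j}.
\]
The product is finite, its factors are positive, and $c$ and the families $W_j$ are definable.

Since uniformity matters here, we recall the proof. Prepare $F$ with respect to each coordinate of $x$. Cut the resulting pieces into cells which, after permuting coordinates, are graphs or are bands between uniformly Lipschitz graphs. This is possible by \cite{Paw}, which holds over every real closed field with a constant depending only on $m$, and hence holds in families. On a band, $|x_m-\vartheta|=|x_m-\zeta|+|\zeta-\vartheta|$, where $\zeta$ bounds the band. The sum is piecewise comparable to one of its terms. The first term is comparable to the distance to a Lipschitz graph. Functions independent of $x_m$ are handled by induction on $m$.

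\smallskip
\noindent\textbf{(CM)} A function is \textbf{constructible} if it lies in the algebra generated by definable functions and logarithms of positive definable functions. If $F(y,x)$ is constructible, then $\int F(y,x)\,dx$ agrees with a constructible function of $y$ wherever it converges absolutely \cite{CM}. Constructible functions are definable in the structure $\R_{\mathrm{an},\exp}$, which is o-minimal \cite{DM94}.

\smallskip
A family of forms $u_t$ on a definable family of manifolds $X_t\subset\R^m$ is called constructible if, for each small $t$, it is given almost everywhere by coefficients that are constructible in $(t,x)$. For twisted forms we first orient the tangent spaces definably, without requiring continuity. Constructible $L^2$ families are preserved by definable bi-Lipschitz pull-backs and by exterior multiplication with bounded definable forms. By (CM), they are also preserved by $K_I$ and $\av$.

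\subsection{Trivialization with uniform constants}
For a finite set $A\subset\R$, and $a,b$ in one component of its complement, put
\[
\ell(a,b)=\Big|\int_a^b\frac{da'}{\dist(a',A)}\Big| .
\]
This quantity increases when $A$ is enlarged. By (P), any definable family of functions $c_y(a)\ge0$ admits a definable family of finite sets $A_y$ such that
\begin{equation}\label{eq:slow}
c_y(a)\le Ce^{C\ell(a,b)}c_y(b).
\end{equation}
The next lemma is a quantitative form of Valette's bi-Lipschitz triviality theorem \cite{V05}. The proof of its first estimate follows his.

\begin{lemma}\label{lem:triv}
Consider finitely many definable families of sets $B_{y,a}\subset[-4,4]^m$, with $a\in[-4,4]$. There are a constant $C$, a definable family of finite sets $A_y\ni\pm4$, and a definable family of homeomorphisms $h_{a,b}=h_{y,a,b}$ of $\R^m$ with the following properties. The map $h_{a,b}$ is defined when $a,b$ lie in one component of $[-4,4]\setminus A_y$. It carries each $B_{y,a}$ onto $B_{y,b}$, and $h_{b,c}h_{a,b}=h_{a,c}$. Moreover
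\[
\operatorname{Lip}(h_{a,b})\le Ce^{C\ell(a,b)},\qquad |h_{a,b}(x)-x|\le C\ell(a,b)\quad\text{for }x\in[-4,4]^m .
\]
\end{lemma}

\begin{proof}
We first obtain everything except the last estimate, for arbitrary definable subsets of $\R^m$. We use induction on $m$, the case $m=0$ being trivial.

By (V1) we may assume that the boundaries of the sets lie in uniformly Lipschitz graphs $\xi_1\le\dots\le\xi_l$. Over a point $x'\in\R^{m-1}$, each set is then a union of some of the points $\xi_i(x')$ and some of the complementary intervals. Partition $\R^{m-1}$ according to which ones occur. Apply (V2) to the functions $F_i=\xi_{i+1}-\xi_i$, with parameters $(y,a)$. By induction there are maps $h'_{a,b}$ of $\R^{m-1}$ preserving all these partitions and all the sets $W_j$.

Enlarge $A_y$ so that the coefficients in (V2) satisfy \eqref{eq:slow}. Then $F_i(b,h'_{a,b}x')$ and $F_i(a,x')$ agree up to a factor $Ce^{C\ell(a,b)}$. Lift $h'_{a,b}$ by mapping each bounded vertical interval affinely onto the corresponding one, and by translating the two unbounded ones. On a bounded band the last component of the lift is
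\[
\xi_i(b,h'_{a,b}x')+\frac{x_m-\xi_i(a,x')}{F_i(a,x')}\,F_i(b,h'_{a,b}x').
\]
The fraction lies in $[0,1]$, so the derivative of this expression is bounded by $Ce^{C\ell(a,b)}$, with a larger $C$. The lifts are continuous, preserve the sets and satisfy the composition law. This completes the induction.

For the last estimate, include the cube $[-4,4]^m$ among the sets. Put
\[
w(a,x)=\limsup_{b\to a}\frac{|h_{a,b}(x)-x|}{|b-a|},\qquad V(a)=\sup_{x\in[-4,4]^m}w(a,x).
\]
For $\lambda>0$ choose definably $x(a)$ in the cube with $w(a,x(a))\ge\frac12\min(V(a),\lambda)$. Let $J$ be an interval of $\ell$-length at most $1$. Fix $a_*\in J$ and set $z(a)=h_{a,a_*}(x(a))$. For $a,b\in J$,
\[
|h_{a,b}(x(a))-x(b)|=|h_{a_*,b}(z(a))-h_{a_*,b}(z(b))|\le C|z(a)-z(b)| .
\]
Thus $w(a,x(a))\le|x'(a)|+C|z'(a)|$ off a finite set. The curves $x$ and $z$ have uniformly bounded variation, so letting $\lambda\to\infty$ gives $\int_JV\le C$. In particular $V$ is finite off a finite set.

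Enlarge $A_y$ so that $V$ is finite and satisfies \eqref{eq:slow} on its complement. Then $V(a)\le C/\dist(a,A_y)$. By the composition law, this bounds the upper derivative of $b\mapsto h_{a,b}(x)$ at every point, and the estimate follows.
\end{proof}

Apply the lemma to the rescaled links $L_r=\{x:|x|=1,\ rx\in S\}$. These are compact $C^1$ manifolds for small $r$. We may assume $0\in A$, so that $\ell(r,r')=|\log(r/r')|$ for small $r,r'$. After dilating $S$ we may take $r_0=1$.

\begin{corollary}\label{cor:cyl}
Put $L=L_1$ and $r=e^{-s}$. Let $g_s$ be the pull-back to $L$ of the metric of $L_r$ under $h_{1,r}$. Then $g_s\le Ce^{C|s-s'|}g_{s'}$. The map $(s,z)\mapsto r\,h_{1,r}(z)$ identifies $(0,\infty)\times L$ with $S^\circ$, and makes $r^{-2}g_S$ uniformly comparable to $ds^2+g_s$.
\end{corollary}

\begin{proof}
We have $r^{-2}g_S=ds^2+|d(h_{1,r}z)|^2$, and $|\partial_s(h_{1,r}z)|\le C$ by the lemma.
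\end{proof}

\section{A parametrix for degenerating families}

We now invert $d$ on a definable family of manifolds, modulo finite rank and with an arbitrarily small polynomial loss. In this section distances between points of $\R^m$ are measured in the sup norm. We write $Q(p,\rho)$ for the open cube of radius $\rho$ about $p$. For an open set $O$, put
\[
O[\rho]=\{x:\dist(x,\R^m\setminus O)>\rho\}.
\]

\begin{theorem}\label{thm:par}
There are constants $A(n,k)$ with the following property. Let $O_t\subset\R^m$ be a uniformly bounded definable family of open sets. Let $X_t$ be a definable family of $n$-dimensional $C^1$ submanifolds, closed in $O_t$. Let $\mu\ge0$ be rational and $\eps>0$, and put $X'_t=X_t\cap O_t[t^\mu]$. For small $t>0$ there are operators $K,K',R$ from $L^2$ forms on $X_t$ to $L^2$ forms on $X'_t$ such that:
\begin{enumerate}
\item $u=dKu+K'du+Ru$ on $X_t'$, for every $k$-form with $u,du\in L^2(X_t)$;
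\item the three operators have norm at most $t^{-A(n,k)\mu-\eps}$;
\item $K'$ preserves constructible $L^2$ families, and the range of $R$ lies in the span of finitely many constructible $L^2$ families.
\end{enumerate}
\end{theorem}

The proof occupies the next three subsections. It is by induction on $n$ and, for fixed $n$, on $k$. For $n=0$ take $R$ to be restriction. A constant dilation, with an arbitrarily small increase of $\mu$, reduces us to $O_t\subset Q(0,1)$. We omit the subscript $t$, and all assertions are for sufficiently small $t$.

Fix a small rational $\theta>0$ and put $\rho_j=t^{j\theta}$. The letter $\Lambda$ denotes various bounds of the form
\[
\Lambda=t^{-A\mu-C\theta}.
\]
Here $A$ depends only on $n$ and $k$, while $C$ may depend on the family and on $\mu$ but \emph{not on $\theta$}. Constant factors may depend on $\theta$, since they are absorbed by $t^{-\theta}$. It suffices to prove the theorem with the bound $\Lambda$.

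An expression $K'du+Ru$ whose operators satisfy (3) is called an \textbf{error term}. Its \textbf{size} is $\|K'\|+\|R\|$.

\subsection{The cover}
Given a point $p$, a radius $\rho\le1$ and a coordinate $x_i$, consider the pair of sets
\begin{equation}\label{eq:pair}
X\cap Q(p,4\rho)\ \supset\ X\cap O[t^\mu/2]\cap Q(p,3\rho).
\end{equation}
Rescale them by $x\mapsto(x-p)/\rho$ and slice them by $x_i=a$. Lemma \ref{lem:triv}, with $y=(t,p,\rho)$, gives finite sets $A_i(t,p,\rho)\subset[-4,4]$. We add to these the critical values of $x_i$ on the larger rescaled set. Nothing so far involves $\theta$, so the constant in that lemma is independent of $\theta$.

By compactness and polynomial boundedness, there is an $M$ with the following property. At all scales below $t^M$ about a point of $X\cap O[t^\mu/2]$, the manifold $X$ is a graph of slope at most $1/2$ over its tangent plane. Choose $J$ with $J\theta>M$. Define finite sets $P_0,\dots,P_J$ by
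\[
P_0=\{0\},\qquad P_{j+1}=\bigcup_{p\in P_j}\Big(p+\rho_j\prod_{i=1}^mA_i(t,p,\rho_j)\Big).
\]

These sets consist of finitely many definable curves in $t$. Hence the ratios $|p-p'|/\rho_j$, for $p,p'\in\bigcup_l P_l$, have limits in $[0,\infty]$. Choose $\tau$ and $\sigma>0$ so that $[\tau-3\sigma,\tau+3\sigma]\subset(1,2)$ contains none of these limits. We discard some of the points by setting
\[
P'_0=P_0,\qquad P'_{j+1}=\{p\in P_{j+1}:d_j(p)<\tau\},\qquad d_j(x)=\dist(x,P'_j)/\rho_j .
\]
A retained point of $P_{j+1}$ has $d_j<\tau-3\sigma$, and a discarded one has $d_j>\tau+3\sigma$. Define shells
\[
\Sigma_j=\{d_j<\tau+\sigma,\ d_{j+1}>\tau-\sigma\}\quad(j<J),\qquad \Sigma_J=\{d_J<\tau+\sigma\}.
\]
Since $\rho_{j+1}/\rho_j\to0$, the inequality $d_{j+1}(x)<2$ implies $d_j(x)<\tau-\sigma$. Therefore
\begin{equation}\label{eq:shell}
\Sigma_j\cap\Sigma_l=\emptyset\qquad\text{if }|j-l|\ge2 .
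\end{equation}

The \textbf{pieces of level $j<J$} are the open sets
\[
U=\Sigma_j\cap O[t^\mu/2]\cap Q(p,3\rho_j)\cap\{(x_i-p_i)/\rho_j\in I\}.
\]
Here $p\in P'_j$, $1\le i\le m$, and $I$ is a component of
\[
\{a\in(-4,4):\dist(a,A_i(t,p,\rho_j))>t^\theta/2\}.
\]
The pieces of level $J$ are defined in the same way, without the last condition. The number of pieces is independent of $t$. For a piece of level $j$ put $\rho_U=\rho_j$. By \eqref{eq:shell}, intersecting pieces have scales that agree up to a factor $t^{-\theta}$.

\begin{lemma}\label{lem:leb}
Every $x\in O[t^\mu]$ satisfies $Q(x,t^{\mu+2\theta}\rho_U)\subset U$ for some piece $U$.
\end{lemma}

\begin{proof}
We have $d_0(x)<\tau$. Let $j\le J$ be the largest index with $d_j(x)\le\tau$, and let $p\in P'_j$ be nearest to $x$. If $j=J$, use the piece attached to $p$.

Otherwise $x$ is at distance greater than $\rho_{j+1}$ from all of $P_{j+1}$. For retained points this holds because $d_{j+1}(x)>\tau$. Discarded points are at distance at least $3\sigma\rho_j$. By the definition of $P_{j+1}$, some coordinate $(x_i-p_i)/\rho_j$ is then at distance greater than $t^\theta$ from $A_i$. The corresponding piece contains the cube about $x$ of radius $\min(\sigma\rho_{j+1},t^\mu/2)$.
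\end{proof}

\subsection{The local parametrices}

\begin{lemma}\label{lem:local}
On $X\cap U$ we have $u=dc^0_U+z^0_U$. Here $c^0_U$ is linear in $u$, with $\|c^0_U\|\le\Lambda\rho_U\|u\|$, and $z^0_U$ is an error term of size at most $\Lambda$.
\end{lemma}

\begin{proof}
A dilation by $\rho$ multiplies the norms of $K$ and $K'$ by $\rho$ and leaves that of $R$ unchanged. We may therefore work in the rescaled picture.

If $U$ has level $J$, then $X\cap U$ lies in a graph which, after rescaling, is definably and uniformly bi-Lipschitz to the unit cube. Apply \eqref{eq:interval} for that cube.

If $U$ has level $j<J$, let $L\supset L'$ be the slices of the rescaled pair \eqref{eq:pair} at the midpoint of $I$. The $\ell$-length of $I$ is at most $C+2\theta\log(1/t)$, and $\dist(\cdot,A_i)>t^\theta/2$ on $I$. By Lemma \ref{lem:triv}, the part of the pair over $I$ is definably $\Lambda$-bi-Lipschitz to $I\times(L,L')$.

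The slice $L$ is a $C^1$ manifold of dimension $n-1$. It is closed in the corresponding slice of the rescaled set $O\cap Q(p,4\rho_j)$, and $L'$ is at distance at least $t^\mu/2$ from the complement of that slice. So the inductive hypothesis applies to $(L,L')$ with $\mu+\theta$ in place of $\mu$ and $\theta$ in place of $\eps$. Apply \eqref{eq:interval} on $I\times L$, and then apply the inductive hypothesis to $\av u$.
\end{proof}

\subsection{Gluing}
We use Weil's \v Cech--de Rham argument. Its number of steps depends only on $k$, so the losses do not accumulate with the number of scales.

Put $e_U=t^{\mu+2\theta}\rho_U/(k+3)$ and $U^{(q)}=U[qe_U]$. By Lemma \ref{lem:leb} the sets $U^{(k+2)}$ cover $X'$. Normalize the functions
\[
\min\big(1,\dist(x,\R^m\setminus U^{(k+1)})/e_U\big)
\]
to obtain a definable partition of unity $\chi_U$ on $X'$. The support of $\chi_U$ lies in $U^{(k)}$. By \eqref{eq:shell}, $|d\chi_U|\le\Lambda/\rho_U$.

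Let $\partial$ be the \v Cech differential, with cochains indexed by all ordered tuples. We construct $q$-cochains $c^q$ and $z^q$, for $0\le q\le k$, on the sets $X\cap U_0^{(q)}\cap\dots\cap U_q^{(q)}$. The cochain $c^q$ has form degree $k-1-q$ and is linear in $u$, and $z^q$ consists of error terms. With $\rho=\rho_{U_0}$ and the convention $\partial c^{-1}=u$, they will satisfy
\begin{equation}\label{eq:zigzag}
\partial c^{q-1}=dc^q+z^q,\qquad \|c^q\|\le\Lambda\rho^{q+1}\|u\|,\qquad \operatorname{size}(z^q)\le\Lambda\rho^q .
\end{equation}

Lemma \ref{lem:local} is the case $q=0$. Given \eqref{eq:zigzag} with $q<k$, we have $d(\partial c^q)=-\partial z^q$. Rescale an intersection of $q+2$ sets $U^{(q)}$ by $\rho^{-1}$. The corresponding intersection of the sets $U^{(q+1)}$ is then at distance greater than $t^{\mu+4\theta}$ from its complement. The theorem in degree $k-1-q$ gives
\[
\partial c^q=dK\partial c^q-K'\partial z^q+R\,\partial c^q
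\]
on the smaller intersection. In the original scale, $\|K\|,\|K'\|\le\Lambda\rho$ and $\|R\|\le\Lambda$. Thus $c^{q+1}=K\partial c^q$ and $z^{q+1}=-K'\partial z^q+R\,\partial c^q$ satisfy \eqref{eq:zigzag}. Property (3) shows that $z^{q+1}$ consists of error terms. At the last step $c^k=0$, for reasons of degree.

For a $q$-cochain $c$, put
\[
\Psi(c)=\sum\chi_{U_0}\,d\chi_{U_1}\wedge\dots\wedge d\chi_{U_q}\wedge c_{U_0\dots U_q}.
\]
Since $\sum\chi_U=1$, we have $d\Psi(c)=\Psi(\partial c)+(-1)^q\Psi(dc)$. Hence
\[
d\Psi(c^q)=\Psi(\partial c^q)+(-1)^q\big(\Psi(\partial c^{q-1})-\Psi(z^q)\big).
\]
With suitable signs these identities telescope to
\[
u=d\sum_{q=0}^k\pm\Psi(c^q)+\sum_{q=0}^k\pm\Psi(z^q)\qquad\text{on }X'.
\]
Each coefficient of $\Psi$ on $q$-cochains is bounded by $\Lambda\rho^{-q}$. The powers of $\rho$ in \eqref{eq:zigzag} cancel this factor. This proves Theorem \ref{thm:par}. \qed

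\begin{corollary}\label{cor:approx}
Let $X_t$ be a uniformly bounded definable family of compact $C^1$ manifolds, and let $\eps>0$. There are finitely many constructible $L^2$ families, spanning a graded space $V_t$, with the following property for small $t$. Every $u$ with $u,du\in L^2(X_t)$ can be written as $u=v+d\eta+\xi$, where $v,dv\in V_t$ and
\[
\|v\|+\|\eta\|\le t^{-\eps}(\|u\|+\|du\|),\qquad \|dv\|+\|\xi\|\le t^{-\eps}\|du\| .
\]
\end{corollary}

\begin{proof}
Apply the theorem in all degrees, with $O$ a large cube, $\mu=0$ and a smaller $\eps$. Then $du=dKdu+Rdu$. Put $\xi=Kdu$ and $u'=u-\xi$, so that $du'=Rdu$. Take $\eta=Ku'$ and $v=K'Rdu+Ru'$. Then $dv=Rdu$.
\end{proof}

\section{The de Rham operator of the links}

The goal of this section is the following result.

\begin{theorem}\label{thm:poincare}
Let $a\in\R$ and $\kappa<1$. Consider the Hilbert space of closed forms $\omega$ on $S^\circ$ with $r^a\omega\in L^2$. On a closed subspace of finite codimension there is a linear operator $P$ such that
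\[
dP\omega=\omega,\qquad \|r^{a-\kappa}P\omega\|\le C\|r^a\omega\| .
\]
\end{theorem}

We use the notation of Corollary \ref{cor:cyl} and put $f=\dim L$. The metrics $g_s$ define equivalent norms $|\cdot|_s$ on the one complex of $L^2$ forms on $L$. The corresponding Laplacians $\Delta_s$ have discrete spectrum. This follows from Lemma \ref{lem:C}, since (C) is local and holds on flat tori.

Let $\Pi$ be the spectral projection of $\Delta_s^{1/2}$ onto $[0,\lambda]$. It commutes with $d$, and
\begin{equation}\label{eq:green}
1-\Pi=dG+Gd,\qquad G=\delta\Delta_s^{-1}(1-\Pi),\qquad\|G\|\le\lambda^{-1}.
\end{equation}
For $v,w$ in the domain of $d$, Stokes' theorem then gives
\begin{equation}\label{eq:high}
\Big|\int_L(1-\Pi)v\wedge w\Big|\le\lambda^{-1}\big(|v|_s|dw|_s+|dv|_s|w|_s\big).
\end{equation}

\subsection{A persistent spectral gap}
Fix a degree $k$. Let $\cN(a,s)$ be the number of eigenvalues of $\Delta_s^{1/2}$ on $k$-forms that are at most $e^{-as}$.

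For $\eps>0$, let $V$ be the spaces of ordinary and of twisted forms given by Corollary \ref{cor:approx} for the links $L_t$, with $t=e^{-s}$. An \textbf{$(a,\eps)$-frame of length $j$} at $s$ consists of $k$-forms $v_1,\dots,v_j$, and $(f-k)$-forms $w_1,\dots,w_j$ of the opposite kind, such that:
\begin{enumerate}
\item the forms and their differentials lie in $V$;
\item the forms have norm at most $2e^{\eps s}$, and their differentials have norm at most $e^{(\eps-a)s}$;
\item the matrix $(\int v_i\wedge w_l)$ is within $1/2$ of the identity in operator norm.
\end{enumerate}

Describe the forms by their coefficients with respect to the spanning families. Then frames form a set definable in $\R_{\mathrm{an},\exp}$. For the norms and pairings this follows from (CM). A distributional identity $dv=v'$ need only be tested against the forms $(\rho-|x-p|)_+\,dx_I$, with $\rho$ small and with a local orientation where needed. Indeed, superpositions of these approximate smooth test forms in $C^1$. They form a definable family, so (CM) applies again.

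\begin{lemma}\label{lem:frames}
Let $0<a'<a-2\eps$ and let $s$ be large.
\begin{enumerate}
\item[(i)] $\cN(a,s)\le\dim V$, and there is an $(a,\eps)$-frame of length $\cN(a,s)$.
\item[(ii)] Let $\Pi$ be the spectral projection for $\lambda=e^{-a's}$. For any $(a,\eps)$-frame, the matrix $(\int\Pi v_i\wedge w_l)$ is within $3/4$ of the identity. In particular its length is at most $\cN(a',s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take orthonormal eigenforms $u_1,\dots,u_j$ with eigenvalues at most $e^{-as}$, where $j\le\dim V+1$. Let $v_i$ and $w_i$ be the forms that Corollary \ref{cor:approx} associates with $u_i$ and $*u_i$. They satisfy (1) and (2). Integrating the terms $d\eta$ by parts gives
\[
\int v_i\wedge w_l=\delta_{il}+O(e^{(2\eps-a)s}).
\]
So they form a frame, and in particular $j\le\dim V$. This proves (i). Part (ii) follows from \eqref{eq:high}, whose right side is $O(e^{(a'+2\eps-a)s})$.
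\end{proof}

\begin{proposition}\label{prop:gap}
There are arbitrarily small $\theta>0$ for which some $\gamma>0$ has the following property. For large $s$, the operator $\Delta_s^{1/2}$ has no eigenvalue in $(e^{-(\theta+\gamma)s},e^{-\theta s}]$. In each degree, the number of smaller eigenvalues is independent of $s$.
\end{proposition}

\begin{proof}
Let $\cN^+(a)$ and $\cN^-(a)$ be the upper and lower limits of $\cN(a,s)$ as $s\to\infty$. For $a>0$ they are finite, by Lemma \ref{lem:frames}(i).

Given $0<a'<a$, choose $\eps$ with $2\eps<a-a'$. Frames of length $\cN^+(a)$ exist for arbitrarily large $s$. By o-minimality they exist for all large $s$. Lemma \ref{lem:frames}(ii) gives $\cN^-(a')\ge\cN^+(a)$.

The function $\cN^+$ is monotone and integer valued. So there are open intervals, arbitrarily close to $0$, on which it is constant for every degree. On such an interval $\cN^-=\cN^+$. Choose $\theta$ and $\theta+\gamma$ in it.
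\end{proof}

\subsection{Growth of the low modes}
Fix $\theta$ and $\gamma$ as in the proposition. Let $\Pi_s$ and $G_s$ be the operators in \eqref{eq:green} for $\lambda=e^{-\theta s}$, and let $E_s$ be the range of $\Pi_s$. On $E_s$ the operator $d$ has norm at most $e^{-(\theta+\gamma)s}$. Define chain maps
\[
T(s',s)=\Pi_{s'}|_{E_s}:E_s\to E_{s'} .
\]
On $E_s$ we have $\Pi_{s''}(1-\Pi_{s'})=d\,\Pi_{s''}G_{s'}+\Pi_{s''}G_{s'}d$. Therefore
\begin{equation}\label{eq:cocycle}
\|T(s'',s)-T(s'',s')T(s',s)\|\le Ce^{CD-\gamma s},\qquad D=\operatorname{diam}\{s,s',s''\}.
\end{equation}
In particular, for large $s$ and $|s-s'|\le1$, the maps $T(s',s)$ and their inverses are uniformly bounded.

For integers $n'\ge n\ge n_0$, with $n_0$ large, put
\[
T_n=T(n+1,n),\qquad U(n',n)=T_{n'-1}\cdots T_n .
\]
Telescoping \eqref{eq:cocycle} gives
\begin{equation}\label{eq:UT}
\|U(n',n)-T(n',n)\|\le Ce^{C(n'-n)-\gamma n},\qquad\|U(n',n)^{\pm1}\|\le e^{C(n'-n)}.
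\end{equation}
For the rest of this subsection we restrict to one degree, in which $E_s$ has dimension $J$.

\begin{lemma}\label{lem:window}
For each sufficiently small $\tau>0$ and each $0\le q\le J$, the limit
\[
\psi_q(\tau)=\lim_{n\to\infty}\frac1n\log\big\|\wedge^qU(\lfloor(1+\tau)n\rfloor,n)\big\|
\]
exists.
\end{lemma}

\begin{proof}
Put $s'=(1+\tau)s$, with $\tau$ small compared with $\gamma$. By \eqref{eq:cocycle} and \eqref{eq:UT}, the singular values of $T(s',s)$ and of $U(\lfloor s'\rfloor,\lfloor s\rfloor)$ agree up to bounded factors. They lie between $e^{-C\tau s}$ and $e^{C\tau s}$. It is therefore enough to treat $T(s',s)$.

Let $\eps$ be small compared with $\gamma$. By Lemma \ref{lem:frames} we can choose a $(\theta+\gamma,\eps)$-frame $v_i(s),w_l(s)$ of length $J$, definably in $\R_{\mathrm{an},\exp}$. Define
\[
A_s:\R^J\to E_s,\quad x\mapsto\sum x_i\Pi_sv_i(s),\qquad B_s:E_s\to\R^J,\quad u\mapsto\Big(\int u\wedge w_l(s)\Big)_l .
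\]
Both maps have norm $O(e^{\eps s})$. By Lemma \ref{lem:frames}(ii), $B_sA_s$ has a bounded inverse. So $A_s^{-1}$ and $B_s^{-1}$ also have norm $O(e^{\eps s})$.

Consider the matrix
\[
M(s)_{li}=\int_Lv_i(s)\wedge w_l(s').
\]
The forms are compared here by means of the definable maps $h_{r,r'}$. By (CM), the pairings of the spanning families are constructible functions of $(r,r')$. Thus $M(s)$ is definable in $\R_{\mathrm{an},\exp}$. Applying \eqref{eq:high} at $s$ and at $s'$ gives
\[
M(s)=B_{s'}T(s',s)A_s+O\big(e^{(C\eps+C\tau-\gamma)s}\big).
\]
The error is exponentially smaller than the least singular value of the main term. Consequently
\[
\tfrac1s\log\|\wedge^qM(s)\|=\tfrac1s\log\|\wedge^qT(s',s)\|+O(\eps)+o(1),
\]
where the constant in $O(\eps)$ depends only on $J$. The left side is bounded and definable in an o-minimal structure, so it converges. Since $\eps$ is arbitrary, the lemma follows.
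\end{proof}

The errors in \eqref{eq:UT} are too large to compare $U$ with $T$ over long ranges. We pass from short to long ranges by a form of the avalanche principle of Goldstein and Schlag \cite{GS}.

\begin{lemma}\label{lem:global}
For each $q$, the sequence $\frac1n\log\|\wedge^qU(n,n_0)\|$ converges.
\end{lemma}

\begin{proof}
We have $|\psi_q(\tau)|\le C\tau$. Divide $[n,(1+\tau_1)n]$ into intervals of ratio $1+\tau$ and use submultiplicativity. This gives
\[
\psi_q(\tau_1)\le\tau_1\psi_q(\tau)/\tau+C\tau .
\]
Hence $\psi_q(\tau)/\tau$ tends to its supremum $\nu_q$ as $\tau\to0$. Dividing $[n_0,n]$ in the same way shows that the upper limit of our sequence is at most $\nu_q$.

The functions $q\mapsto\log\|\wedge^qU\|$ are concave, and so is $q\mapsto\nu_q$. It therefore suffices to prove the matching lower bound for $q=0$, for $q=J$, and for those $q$ with
\[
\Gamma:=2\nu_q-\nu_{q-1}-\nu_{q+1}>0 .
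\]
For $q=0$ and $q=J$ the norms are multiplicative, and the bound is immediate.

Suppose $\Gamma>0$, and fix $0<\beta<\Gamma/8$. Take $\tau$ small. Starting from a large integer, define $n_{j+1}=\lfloor(1+\tau)n_j\rfloor$. Let $A_j$ be $\wedge^qU(n_{j+1},n_j)$ divided by its norm. The second singular value of $A_j$ is
\[
\frac{\|\wedge^{q-1}U\|\,\|\wedge^{q+1}U\|}{\|\wedge^qU\|^2},\qquad U=U(n_{j+1},n_j).
\]
We apply Lemma \ref{lem:window} with $\tau$ and with $2\tau+\tau^2$. For small $\tau$ and large $j$, it shows that this singular value is at most $\delta_j=e^{-\Gamma\tau n_j/2}$, and that
\[
\|A_{j+1}A_j\|\ge b_j:=e^{-\beta\tau n_j}.
\]

Write $A_j=\langle\,\cdot\,,x_j\rangle y_j+O(\delta_j)$, with unit vectors $x_j$ and $y_j$. Then $|\langle y_j,x_{j+1}\rangle|\ge b_j/2$ for large $j$. Note that $\delta_j=o(b_{j-1}b_j)$. Hence a unit vector $z$ with $|\langle z,x_j\rangle|\ge b_{j-1}/4$ satisfies
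\[
|A_jz|\ge b_{j-1}/4,\qquad|\langle A_jz,x_{j+1}\rangle|\ge|A_jz|\,b_j/4 .
\]
By induction, $\|A_j\cdots A_{j_0}\|\ge\prod_{i=j_0}^j(b_{i-1}/4)$ for large $j_0$.

Restore the normalizing factors, and use $\tau\sum_{i\le j}n_i\sim n_{j+1}$. The lower limit of our sequence is then at least $\psi_q(\tau)/\tau-\beta-C\tau$. Let $\tau\to0$ and then $\beta\to0$.
\end{proof}

\begin{proposition}\label{prop:perron}
Let $b\in\R$ and $\eps>0$. Suppose $\beta_n\in E_{n+1}$ satisfies $|\beta_n|_{n+1}\le e^{bn}$. Then
\[
a_{n+1}-T_na_n=\beta_n\qquad(n\ge n_0)
\]
has a solution, depending linearly on $(\beta_n)$, with $|a_n|_n\le Ce^{(b+\eps)n}$.
\end{proposition}

\begin{proof}
We use the deterministic form of Oseledets' theorem \cite[Proposition 1.3]{Ru}. Suppose $\limsup\frac1n\log\|T_n\|\le0$, and suppose $\frac1n\log\|\wedge^qU_n\|$ converges for every $q$, where $U_n=U(n,n_0)$. Then $(U_n^*U_n)^{1/2n}$ converges. Moreover an eigenvector $e_i$ of the limit, with eigenvalue $e^{\chi_i}$, satisfies $|U_ne_i|=e^{(\chi_i+o(1))n}$.

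The hypotheses hold by Lemma \ref{lem:global}, and the $\chi_i$ are finite by \eqref{eq:UT}. Since $|\det U_n|=e^{(\sum\chi_i+o(1))n}$, Cramer's rule shows that the basis dual to $(U_ne_i)$ has norms at most $e^{(-\chi_i+o(1))n}$.

In the bases $(U_ne_i)$ the equation reads $a^i_{n+1}-a^i_n=\beta^i_n$, where $|\beta_n^i|\le Ce^{(b+\eps'-\chi_i)n}$. We choose $\eps'\in(0,\eps)$ so that $b+\eps'\ne\chi_i$ for all $i$. Sum forward from $n_0$ if $b+\eps'>\chi_i$, and backward from infinity otherwise.
\end{proof}

\subsection{The local Poincar\'e lemma}

\begin{proof}[Proof of Theorem \ref{thm:poincare}]
Work with the metric $ds^2+g_s$. The $g_S$-norm of a $k$-form $\omega$ is comparable to the norm of $r^{(f+1)/2-k}\omega$ in this metric. So it suffices to prove the following, for each $b\in\R$ and $\eps>0$. If $\omega$ is closed and $e^{-bs}\omega\in L^2$, then, subject to finitely many continuous linear conditions, $\omega$ has a primitive $\eta$ with $e^{-(b+\eps)s}\eta\in L^2$, depending linearly and boundedly on $\omega$. Closed functions form a finite dimensional space, so we assume $k\ge1$.

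Write $\omega=\alpha(s)+ds\wedge\beta(s)$, and put
\[
\alpha_n=\int_n^{n+1}\alpha(s)\,ds,\qquad\xi_n(s)=\int_n^{n+1}\int_{s'}^s\beta(s'')\,ds''\,ds' .
\]
Then $\alpha_n$ is closed and $\omega=\alpha_n+d\xi_n$ on the whole cylinder. The difference $\beta_n=\xi_n-\xi_{n+1}$ is independent of $s$, and
\[
d\beta_n=\alpha_{n+1}-\alpha_n,\qquad|\alpha_n|_n+|\beta_n|_n\le Ce^{bn}\|e^{-bs}\omega\| .
\]
Suppose we find forms $a_n$ and $b_n$ on $L$, for $n\ge n_0$, with
\begin{equation}\label{eq:discrete}
da_n=\alpha_n,\qquad a_{n+1}-a_n-db_n=\beta_n .
\end{equation}
Then $\eta_n=a_n+\xi_n$ is a primitive of $\omega$, and $\eta_{n+1}-\eta_n=db_n$. Let $\chi$ be a smooth function equal to $0$ near $0$ and to $1$ near $1$. We obtain a global primitive by setting
\[
\eta=\eta_n+d\big(\chi(s-n)b_n\big)\ \text{ on }[n,n+1]\times L,\qquad\eta=\eta_{n_0}\ \text{ for }s\le n_0 .
\]
It has the required bound if $|a_n|_n+|b_n|_n\le Ce^{(b+\eps/2)n}\|e^{-bs}\omega\|$.

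To solve \eqref{eq:discrete}, choose $\theta<\eps/8$ in Proposition \ref{prop:gap}. Substituting $a_n+G_n\alpha_n$ for $a_n$ reduces us to the case $\alpha_n\in E_n$. This changes $\beta_n$ and costs a factor $e^{\theta n}$. By Proposition \ref{prop:perron}, at the cost of a factor $e^{\eps n/4}$, we find $a_n\in E_n$ with
\[
a_{n+1}-T_na_n=\Pi_{n+1}\beta_n .
\]
Applying $d$ shows that $z_n=\alpha_n-da_n\in E_n$ satisfies $z_{n+1}=T_nz_n$.

Impose the finitely many conditions $z_{n_0}=0$. Then $da_n=\alpha_n$ for all $n$. The form $a_{n+1}-a_n-\beta_n$ is now closed and is annihilated by $\Pi_{n+1}$. By \eqref{eq:green} it equals $db_n$, where
\[
b_n=G_{n+1}(a_{n+1}-a_n-\beta_n).
\]
The total loss in the exponent is $2\theta+\eps/4<\eps/2$.
\end{proof}

\section{$L^2$ cohomology and the Hodge theorem}

We now return to admissible spaces. All the properties of mezzoperversities are proved in a single induction on codimension.

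\begin{proposition}\label{prop:ind}
The following hold for admissible spaces $\hX$ whose strata have codimension at most $e$.
\begin{enumerate}
\item[(a)] The sheaves $\mathbf H^p$ in Definition \ref{def:mezzo} are local systems of finite rank.
\item[(b)] If $M$ is a connected Lipschitz manifold, the boundary conditions defined by mezzoperversities on $M\times\hX$ are exactly the conditions $M\times\cD_\cW$.
\item[(c)] $\cD_\cW^\perp=\cD_{D\cW}$ for a mezzoperversity $D\cW$ on forms of the opposite kind.
\item[(d)] $\cD_\cW$ has property (C).
\end{enumerate}
\end{proposition}

For $e=0$ these statements reduce, in bi-Lipschitz charts, to the case of a flat torus. Assume that they hold for $e-1$. Let $Y$ be the stratum of codimension $e$, and let $\cD$ be the condition given by a mezzoperversity on $\hX\setminus Y$.

\subsection{The normal slice}
Choose a chart $B\times N$ at a point of $Y$, so that $\dim N=e$. Over each component $S_i^\circ$ of $S^\circ$, part (b) shows that $\cD=(B\times S_i^\circ)\times\cD_{\cW_i}$ for a mezzoperversity $\cW_i$ on $Z$. Thus $\cD=B\times\cD^\circ$, where $\cD^\circ$ is a condition on $N^\circ$.

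The same formula extends $\cD^\circ$ to the double $\hN$ with its vertices removed. There it satisfies (c) and (d). Let $D_{\max}$ and $D_{\min}$ be its extreme extensions to $\hN$. Their duals are, respectively, the minimal and the maximal extension of $(\cD^\circ)^\perp$.

\begin{lemma}\label{lem:slice}
Let $\kappa=\min(c,1/2)$, and let $E$ be the Hilbert space of closed $L^2$ sections of $\cD^\circ$ over $N^\circ$. There is a bounded operator $P:E\to r^\kappa L^2$, with values in sections of $\cD^\circ$, such that $1-dP$ is a bounded operator of finite rank on $E$.
\end{lemma}

\begin{proof}
By induction, each $\cD_{\cW_i}$ has (C) on the compact space $Z$. Lemma \ref{lem:prod}(iii) gives $u=dGu+\Pi u$ for $u\in E$. Since $G$ lowers the degree in $Z$ by one, $\|r^{-c}Gu\|\le C\|u\|$.

Write $\Pi u=\sum u_l\wedge h_l$, where the $h_l$ are orthonormal harmonic forms on $Z$. The $u_l$ are closed forms on $S^\circ$, and
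\[
\|u_l\wedge h_l\|=\|r^{a_l}u_l\|,\qquad a_l=c(\tfrac12\dim Z-\deg h_l).
\]
Apply Theorem \ref{thm:poincare} to each $u_l$, extending its operator by zero on the orthogonal complement of its domain.
\end{proof}

\begin{lemma}\label{lem:vertex}
The conditions $D_{\max}$ and $D_{\min}$ have property (C).
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $D_{\max}$. By induction we need only work near a vertex. Let $u_j\in D_{\max}$ and $v_j\in D_{\max}^\perp$ be weakly null in the graph norm and supported in $\{r\le r_0/2\}$.

Put $\eta_j=Pdu_j$. The forms $d(u_j-\eta_j)=(1-dP)du_j$ tend to zero in a fixed finite dimensional space of exact forms. They therefore have primitives $\zeta_j$, sections of $\cD^\circ$, that tend to zero in $L^2$. Put $\xi_j=P(u_j-\eta_j-\zeta_j)$. Then $u_j-\eta_j-d\xi_j\to0$ in $L^2$. Both $\eta_j$ and $\xi_j$ are bounded in $r^\kappa L^2$ and weakly null in the graph norm.

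Since $v_j\in D_{\max}^\perp$, we may integrate by parts:
\[
\int u_j\wedge v_j=\int\eta_j\wedge v_j\pm\int\xi_j\wedge dv_j+o(1).
\]
Split both integrals with a cutoff at $r=\rho$. The parts near the vertex are $O(\rho^\kappa)$, uniformly in $j$. The other parts tend to zero by (C) for $\cD^\circ$. Now let $\rho\to0$.
\end{proof}

By Lemma \ref{lem:C}, both complexes on $\hN$ have finite dimensional cohomology. Hence so does their quotient. This quotient is a direct sum over the two vertices, and we let $Q$ be the summand at $o$. It is a complex of Hilbert spaces with bounded differential. Its coboundaries are closed, because they form the range of a bounded operator and have finite codimension in the cocycles.

Given $p$ and a subspace $W\subset H^p(Q)$, let $\widetilde W\subset Q^p$ be the space of cocycles whose class lies in $W$. Let $D_W$ be the preimage in $D_{\max}$, at both vertices, of the closed subcomplex
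\begin{equation}\label{eq:trunc}
\cdots\to Q^{p-2}\to Q^{p-1}\to\widetilde W\to0\to\cdots .
\end{equation}

\begin{lemma}\label{lem:DW}
$D_W$ is a boundary condition with property (C). Its dual has the same form, with $e-1-p$ in place of $p$ and the annihilator of $W$ in place of $W$.
\end{lemma}

\begin{proof}
Let $\phi$ be a Lipschitz function vanishing at $o$, and let $u\in D_{\max}$. The functions $\phi_\eps=\operatorname{sign}(\phi)(|\phi|-\eps)_+$ vanish near $o$. By dominated convergence, $\phi_\eps u\to\phi u$ in the graph norm. So a Lipschitz function acts on $Q$ as multiplication by its value at $o$, and $D_W$ is a boundary condition.

Let $Q'$ be the quotient complex for the dual condition. The pairing $[\cdot,\cdot]$ is nondegenerate on $Q^k\times Q'^{\,e-1-k}$, and $[du,v]=\pm[u,dv]$. The space $\widetilde W$ lies between the coboundaries and the cocycles, so the same is true of its annihilator. This identifies the dual.

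For (C), let $u_j$ have degree $k$ and $v_j$ have degree $e-k$. If $k\le p$, then $u_j\in D_{\max}$ and $v_j\in D_{\max}^\perp$. If $k>p$, then $u_j\in D_{\min}$ and $v_j\in D_{\min}^\perp$. In either case Lemma \ref{lem:vertex} applies.
\end{proof}

\subsection{The inductive step}
Regard the chart as an open subset of $\T\times\hN$. Lemma \ref{lem:prod}(i) shows that
\[
\cD_{\max}=B\times D_{\max},\qquad\cD_{\min}=B\times D_{\min}.
\]
For the first equality, apply it after cutting off near the vertices. For the second, approximate by trigonometric polynomials.

Every germ of a section extends to $\T\times\hN$ after multiplication by a cutoff. By Lemma \ref{lem:prod}(ii), formula \eqref{eq:interval} on small cubes descends to $\cD_{\max}/\cD_{\min}$. Thus pull-back identifies the constant sheaf $H^p(Q)$ with $\mathbf H^p|_B$, and the inverse is induced by $\av$. This proves (a).

A flat subbundle $W$ is given over $B$ by a subspace $W\subset H^p(Q)$. We claim that
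\begin{equation}\label{eq:localform}
\cD_W=B\times D_W .
\end{equation}
Pull-backs of sections of $D_W$ are among the generators of $\cD_W$, which gives one inclusion.

For the other, we check the three kinds of generator. First, $\cD_{\min}\subset B\times D_W$. Next, a section of $\cD_{\max}$ of degree less than $p$ has Fourier coefficients of degree less than $p$ on $\hN$, so it lies in $B\times D_W$. Finally, a generator of the third kind is locally a sum of three terms: the pull-back of a section of $D_W$, the differential of a section of degree $p-1$, and a section of $\cD_{\min}$. This proves \eqref{eq:localform}.

Part (d) now follows from Lemmas \ref{lem:DW} and \ref{lem:prod}(iii).

By Lemmas \ref{lem:DW} and \ref{lem:prod}(i), the condition $\cD_W^\perp$ has the form \eqref{eq:localform} in each chart, with degree $e-1-p$ and some subspace $W'$. This subspace can be described without a chart. It consists of the classes of those sections of $\cD_W^\perp$ of degree $e-1-p$ whose differentials satisfy the minimal condition. The subspaces $W'$ therefore form a flat subbundle, which proves (c).

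For (b), the inductive hypothesis gives the assertion off $M\times Y$. In charts $B'\times B\times N$, with $B'\subset M$, the proof of (a) shows that the local systems on $M\times Y$ are the pull-backs of those on $Y$. Since $M$ is connected, the degree and the flat subbundle are also pulled back. By \eqref{eq:localform} the resulting condition is
\[
(B'\times B)\times D_W=B'\times(B\times D_W).
\]
This proves (b), and with it Proposition \ref{prop:ind}. \qed

\subsection{Conic metrics}\label{sec:conic}
Suppose that $S$ is a half-line and $c\ge1$, and put $f=\dim Z$. Let $u\in D_{\max}$ be supported near $o$. Then
\[
u=\Pi u+dGu+Gdu .
\]
The forms $Gu$ and $Gdu$ lie in $rL^2\cap D_{\max}$. Using the cutoffs $\chi(r/\eps)$, we see that this space is contained in $D_{\min}$.

Write $\Pi u=\sum(a_l(r)+b_l(r)\,dr)\wedge h_l$. The terms containing $dr$ lie in $D_{\min}$, by the same cutoffs. The function $a_l$ lies in the Sobolev space $H^1(r^{c(f-2\deg h_l)}dr)$. Functions vanishing near $0$ are dense in this space when the exponent has absolute value at least $1$. When the exponent is $0$, their closure is given by $a_l(0)=0$. Therefore
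\[
Q\cong H^{f/2}_\cW(Z),
\]
concentrated in degree $f/2$, and $Q=0$ if $f$ is odd.

On a smoothly stratified space with an iie metric, $\mathbf H^{f/2}$ is thus the middle cohomology bundle of the links, with its natural flat structure. Choosing $p=f/2$ gives the mezzoperversities of \cite{ALMP}. Other values of $p$ repeat the choices $W=0$ and $W=\mathbf H^{f/2}$.

Taking Fourier coefficients in a chart, we see that the class of $u\in\cD_{\max}$ modulo $\cD_{\min}$ is a current $\alpha(u)$ on $Y$ with coefficients in this bundle. By \eqref{eq:localform}, $u\in\cD_W$ exactly when these coefficients lie in $W$.

The current $\alpha(u)$ is determined by Stokes' formula. Let $\beta$ be a smooth compactly supported form on $Y$ with coefficients in the middle degree harmonic forms for the dual condition, and let $\phi(r)$ be a cutoff equal to $1$ near $0$. Then $[u,\phi(r)\beta]$ is, up to sign, the pairing of $\alpha(u)$ with the class of $\beta$. The leading coefficient used to define the domain of $d$ in \cite[\S5]{ALMP} satisfies the same formula. The two domains therefore agree, stratum by stratum.

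\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
The global sections of $\cD_\cW$ form a Hilbert complex, so its de Rham operator is self-adjoint. The resolvent is compact by Proposition \ref{prop:ind}(d) and Lemma \ref{lem:C}. The Kodaira decomposition and the Hodge isomorphism follow \cite{BL}. The definition of $\cD_\cW$ involves only the quasi-isometry class of the metric, and the comparison with \cite{ALMP} was just made.

A set as in Corollary \ref{cor:main} is admissible with $Z$ a point, once its isolated points are discarded. Taking $p$ large gives the maximal complex, and taking $p$ negative gives the minimal one.
\end{proof}

\section{Poincar\'e duality}

Suppose that $\hX$ is compact and $X$ is oriented. Ordinary and twisted forms are then identified, so $\cW$ and $D\cW$ are mezzoperversities of the same kind. At a stratum of codimension $e$, passing to the dual replaces $p$ by $e-1-p$ and $W$ by its annihilator. We call $\cW$ \textbf{self-dual} if $\cD_{D\cW}=\cD_\cW$.

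\begin{proof}[Proof of Theorem \ref{thm:dual}]
By Proposition \ref{prop:ind}(c), $\int d(u\wedge v)=0$ for $u\in\cD_\cW(d)$ and $v\in\cD_{D\cW}(d)$. So integration descends to cohomology.

The domain of $d+\delta$ is $\cD_\cW(d)\cap *\cD_{D\cW}(d)$. Hence the Hodge star maps $\cH^k_\cW(\hX)$ isomorphically onto $\cH^{n-k}_{D\cW}(\hX)$. Nondegeneracy follows from Theorem \ref{thm:main} and the identity $\int u\wedge*u=\|u\|^2$.

If $\cW$ is self-dual and $4$ divides $n$, the involution defined by the Hodge star preserves the domain of $d+\delta$ and anticommutes with this operator. The signature operator is therefore Fredholm, and its index is the trace of the involution on harmonic forms. The involution exchanges the degrees $k$ and $n-k$, so only the degree $n/2$ contributes. In that degree the trace is the signature of the intersection pairing.
\end{proof}

\end{document}
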